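\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{convention}[thm]{Convention}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\V}{\mathbf V}
\newcommand{\W}{\mathbf W}
\newcommand{\E}{\mathbf E}
\newcommand{\cusp}{\mathbf S}
\newcommand{\tate}{\mathbf L}
\newcommand{\A}{\mathcal A}
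\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}

\title[Local systems on moduli of genus two curves]{Cohomology of local systems on moduli of genus two curves with level structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the individual cohomology groups of symplectic local systems on the moduli space of genus two curves with a level $N$ structure. We show that the Gysin maps from $H^0$ and $H^1$ of the locus of products of elliptic curves are injective, at every level, once the local system has weight greater than $10$, and that the impure part of $H^2$ is bounded independently of the level. The cusp forms which contribute to it are exactly the $21$ multiplicative eta products of weight at least two. In level one this proves a conjecture of Petersen, and determines the cohomology of every symplectic local system on $\M_2$ in every degree.
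\end{abstract}

\maketitle

\section{Introduction}

For $a\geq b\geq 0$, the irreducible representation $W_{a,b}$ of $\Sp_4$ defines a variation of Hodge structure $\W=\W_{a,b}$ of weight $a+b$ on the moduli space $\A_2[N]$ of principally polarized abelian surfaces with a level $N$ structure. We may restrict it to the open subspace $\M_2[N]$ of Jacobians of smooth curves. The cohomology of all fibre powers of the universal genus two curve is assembled from the cohomology of these local systems.

On $\A_2[N]$ the cohomology is accessible through automorphic forms. For $N=1$ it was determined in each degree by Petersen \cite{P2}, confirming a conjecture of Faber and van der Geer \cite{FvdG}. On the complement $\D[N]$ of $\M_2[N]$, which parametrizes products of elliptic curves, it is given by Eichler--Shimura theory and the branching formula of \cite{P1}. Subtracting, one obtains Euler characteristics on $\M_2[N]$; see also \cite{Getzler,BFG}. To obtain the individual groups one has to know the Gysin maps
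\[ \gamma_i\colon H^i(\D[N],\W)(-1)\to H^{i+2}(\A_2[N],\W),\qquad i=0,1. \]

For $N=1$ the kernel of $\gamma_0$ was found in \cite{P3}, where it is used to disprove the Gorenstein conjecture in compact type. Petersen conjectured that $\gamma_1$ is injective whenever $\SL_2(\Z)$ has a cusp form of weight $a+b+4$. The conjecture is recorded by Watanabe \cite[Section 7]{Watanabe}, who proved it on Eisenstein classes. On cuspidal classes, $\gamma_1$ is a period of Yoshida lifts. Lemma \cite{Lemma} and Sweeting \cite{Sweeting} have shown that such periods do not vanish identically on a generic endoscopic representation, which does not decide injectivity on a given divisor.

In this article we treat all levels and all local systems together. The kernel of $\gamma_1$ is the quotient of $H^2(\M_2[N],\W)$ by its pure part, of weight $a+b+2$. It has a cuspidal piece of weight $a+b+3$ and an Eisenstein piece of weight $2a+4$. The source of $\gamma_1$ has dimension of order $N^7$, but the kernel turns out to be sporadic. For a newform $g$ with rational coefficients, write $H_g$ for its two-dimensional Hodge structure.

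\begin{thm}\label{main} Let $N\geq 1$ and $a\geq b\geq 0$.
\begin{enumerate}
\item If $a+b>10$, then $\gamma_0$ and $\gamma_1$ are injective.
\item The Hodge structure $\mathrm{gr}^W_{a+b+3}H^2(\M_2[N],\W_{a,b})$ is zero if $b>0$. If $b=0$, it is a sum of copies of $H_g(-1)$, where $g$ runs over the eta products in Table \ref{etatable} with $k=a+2$ and $n\mid N$, and each of these occurs.
\item There is an absolute constant $N_0$ such that the kernel of $\gamma_1$ is pulled back from level $\gcd(N,N_0)$.
\end{enumerate}
\end{thm}

\begin{table}[ht]
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|l||c|c|l||c|c|l|}
\hline
$k$&$(m,n)$&$g$&$k$&$(m,n)$&$g$&$k$&$(m,n)$&$g$\\ \hline
12&$(1,1)$&$1^{24}$&4&$(2,4)$&$2^44^4$&2&$(1,14)$&$1^12^17^114^1$\\
8&$(1,2)$&$1^82^8$&4&$(3,3)$&$3^8$&2&$(1,15)$&$1^13^15^115^1$\\
6&$(1,3)$&$1^63^6$&3&$(1,7)$&$1^37^3$&2&$(2,10)$&$2^210^2$\\
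6&$(2,2)$&$2^{12}$&3&$(1,8)$&$1^22^14^18^2$&2&$(2,12)$&$2^14^16^112^1$\\
5&$(1,4)$&$1^42^24^4$&3&$(2,6)$&$2^36^3$&2&$(3,9)$&$3^29^2$\\
4&$(1,5)$&$1^45^4$&3&$(4,4)$&$4^6$&2&$(4,8)$&$4^28^2$\\
4&$(1,6)$&$1^22^23^26^2$&2&$(1,11)$&$1^211^2$&2&$(6,6)$&$6^4$\\ \hline
\end{tabular}
\end{center}
\caption{The symbol $\prod d^{r_d}$ stands for $g=\prod\eta(d\tau)^{r_d}$, a newform of weight $k$ and level $mn$.}
\label{etatable}
\end{table}

The bound in (1) is sharp. Beyond it, each $H^i(\M_2[N],\W)$ is determined up to semisimplification by the cohomology of $\A_2[N]$ and by elliptic modular forms. The forms in (2) are precisely the multiplicative eta products of integral weight $k\geq 2$ classified by Dummit, Kisilevsky and McKay \cite{DKM}; see also \cite{Koike}. For instance, $H^2(\M_2[N],\Q)$ has a piece of weight three if and only if $N$ is divisible by one of $6,8,9,10,11,14,15$. We do not compute $N_0$, or the multiplicities in (2). For $N=1$, however, the answer is complete: Theorem \ref{levelone} gives every cohomology group, and contains Petersen's conjecture.

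The article is organized as follows. Section 2 describes $\D[N]$ and its behaviour at the boundary. In Section 3 we compute the intersection form on the image of $\gamma_1$, capping off cycles at infinity in the manner of Funke and Millson \cite{FM1,FM2}. This identifies the cuspidal kernel with an eigenspace of an averaging operator on the symplectic planes in $(\Z/N)^4$. Section 4 bounds the spectrum of this operator, and in Section 5 the bound is compared with the valence formula. Section 6 treats Eisenstein classes, and Section 7 specializes to level one.

\begin{convention} Cohomology is taken in the category of rational mixed Hodge structures, and scalars are extended to $\C$ when convenient. We write $H_!$ for the image of $H_c$ in $H$. Throughout,
\[ k=a-b+2,\qquad t=\frac{(a+2)(b+1)}{12}. \]
The cohomology in level $N$ consists of the invariants in that of any multiple of $N$. In geometric arguments we therefore assume that $12\mid N$.
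\end{convention}

\section{The locus of products}

Let $\Lambda=\Z^4$ with its standard symplectic form.

\begin{defn} A \emph{symplectic pair} in $\Lambda$ or $\Lambda/N$ is a pair $(e,e')$ with $\la e,e'\ra=1$. A \emph{plane} is a submodule $P$ spanned by a symplectic pair.\end{defn}

The divisor $\D[N]$ is the disjoint union of surfaces $Y_P\times Y_{P^\perp}$, indexed by the unordered pairs $\{P,P^\perp\}$ of planes in $\Lambda/N$. A symplectic basis of $P$ identifies $Y_P$ with the modular curve $Y(N)$. Write $\V_j$ for the $j$th symmetric power of the standard local system on a modular curve. By \cite[Proposition 3.4]{P1}, the restriction of $\W$ to $Y_P\times Y_{P^\perp}$ is
\begin{equation}\label{branch}
\bigoplus_{i=0}^b\ \bigoplus_{j=0}^{a-b}(\V_{a-b+i-j}\boxtimes \V_{i+j})(i-b).
\end{equation}
In particular, for $P\subset\Lambda$ the subspace $W_P\subset W=W_{a,b}$ fixed by $\SL(P^\perp)$ is isomorphic to $\Sym^{k-2}P$. We fix these isomorphisms $\Sp(\Lambda)$-equivariantly. The K\"unneth formula gives
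\begin{equation}\label{H1D}
H^1(\D[N],\W)=\bigoplus_{P\subset\Lambda/N}H^1(Y_P,\V_{k-2})(-b).
\end{equation}
The group $H^0(\D[N],\W)$ vanishes unless $a=b$, and is then a space of functions on the set of planes.

The spaces $\M_2[N]$ and $\D[N]$ are affine, and $H^1(\A_2[N],\W)=0$ by \cite[Section 16]{BMS}. So the Gysin sequence gives $H^1(\M_2[N],\W)=\ker\gamma_0$ and, omitting $N$ and $\W$, exact sequences
\begin{gather*}
0\to\coker\gamma_0\to H^2(\M_2)\to\ker\gamma_1\to0,\\
0\to\coker\gamma_1\to H^3(\M_2)\to H^2(\D)(-1)\to H^4(\A_2)\to0.
\end{gather*}

We recall the structure of $\A_2[N]$ near a one-dimensional cusp \cite{HKW}. These cusps are modular curves $Y_u$, attached to the symplectic modules $u^\perp/u$, where $u$ runs over the primitive vectors of $\Lambda/N$ up to sign. In the partial toroidal compactification there is a divisor over $Y_u$ which is fibred in elliptic curves, and its normal bundle has degree $-2N$ on the fibres. In coordinates $(\begin{smallmatrix}\tau&z\\ z&\tau'\end{smallmatrix})$, its equation is $e^{2\pi i\tau'/N}=0$. The closure of $\D[N]$ meets it transversally in $N^2$ disjoint sections, such as $z=0$, one for each plane $P\subset u^\perp$. The resulting identification $Y_P\cong Y_u$ is the one induced by $P\cong u^\perp/u$.

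Let $B_u\to Y_u$ be the boundary of a tubular neighbourhood of this divisor. Its fibre $F$ is a circle bundle over an elliptic curve. It is a quotient of the Heisenberg group, the unipotent radical of the stabilizer of $u$. By the theorems of van Est and Kostant \cite{Kostant}, the local systems $H^1(F,\W)$ and $H^2(F,\W)$ on $Y_u$ are both isomorphic to $\V_{a+1}$. In particular they have no invariants or coinvariants.

It follows that the degree two intersection cohomology of the Satake compactification surjects onto $H^2(\A_2[N],\W)$, since the cokernel embeds in $\bigoplus_uH^0(Y_u,H^2(F,\W))$. Hence $\coker\gamma_0$ is pure of weight $a+b+2$. By \eqref{H1D} and Eichler--Shimura theory, $\ker\gamma_1$ has weights $a+b+3$ and $2a+4$. Its part of weight $a+b+3$ consists of the inner classes.

\section{An intersection formula}

\begin{defn} Let $\sigma$ be a unitary representation of $\SL_2(\Z/N)$. For a free symplectic $\Z/N$-module $Q$ of rank two, let $\sigma(Q)$ be the space of equivariant maps from the set of symplectic bases of $Q$ to $\sigma$. Put $I(\sigma)=\bigoplus_P\sigma(P)$, and define
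\[ R\colon\bigoplus_u\sigma(u^\perp/u)\to I(\sigma),\qquad (R\phi)_P=\avg_{u\in P^\perp}\phi_u. \]
Here $u$ runs over primitive vectors up to units, and we use the isomorphism $P\cong u^\perp/u$. For the mean square norms, the adjoint of $R$ is the average over $P\subset u^\perp$. We put $\Delta=RR^\ast$.
\end{defn}

Clearly $0\leq\Delta\leq1$. If elements of $I(\sigma)$ are viewed as equivariant functions on symplectic pairs, then
\begin{equation}\label{Delta}
\Delta\alpha(e,e')=\avg_{u,x,y}\alpha(e+xu,e'+yu),
\end{equation}
where $u$ is primitive and orthogonal to $e$ and $e'$, and $x,y$ are arbitrary. There are $N^4\prod_{p\mid N}(1+p^{-2})$ planes, but only $N^3\prod_{p\mid N}(1+p^{-1})(1+p^{-2})$ primitive vectors up to units. So $\Delta$ has a nonzero kernel if $\sigma\neq0$.

The vector field $\eta(\tau)^{-2}\eta(\tau')^{-2}\partial/\partial z$ trivializes the normal bundle of a component of $\D[N]$. We use it to push $\D[N]$ slightly off itself. A plane $P\subset u^\perp$ gives a fibre $C_P$ of the circle bundle $F$, and we denote its push-off by $C'_P$. Every $w\in\Sym^{k-2}(u^\perp/u)\cong W_P$ defines a flat section of $\W$ along these circles. We orient $F$ as the boundary of the disc bundle, and let $(\ ,\ )$ be the invariant form on $W$.

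\begin{lem}\label{link} The cycle $C_P\otimes w$ is null-homologous in $F$. Its linking number with $C'_{P'}\otimes w'$ is
\[ \Big(\frac1{N(a+2)(b+1)}-\delta_{P,P'}\frac N{12}\Big)(w,w'). \]
\end{lem}

\begin{proof} Lift $P$ and $u$ to $\Lambda$. Identify $\mathfrak{sp}_4$ with $\Sym^2\Lambda_\Q$ under the Poisson bracket, and choose symplectic bases $e,e'$ of $P$ and $u,u'$ of $P^\perp$. The Heisenberg algebra is spanned by $X=ue$, $Y=ue'$ and $Z=[X,Y]=u^2$. The elements $\bar X=u'e/2$ and $\bar Y=u'e'/2$ satisfy $[Z,\bar X]=X$ and $[Z,\bar Y]=Y$. Define an invariant $\W$-valued one-form $\xi$ on $F$ by
\[ \xi(X)=\bar Xw,\qquad \xi(Y)=\bar Yw,\qquad \xi(Z)=w. \]
As $Zw=0$, we have $d\xi(X,Z)=d\xi(Y,Z)=0$, and
\[ d\xi(X,Y)=(X\bar Y-Y\bar X-1)w. \]
Up to a constant factor and a multiple of $uu'$, the element $X\bar Y-Y\bar X$ is the Casimir element of $\mathfrak{sp}_4$ minus those of $\mathfrak{sl}(P)$ and $\mathfrak{sl}(P^\perp)$. So it acts on $W_P$ by a fixed multiple of
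\[ a(a+4)+b(b+2)-(a-b)(a-b+2)=2(ab+a+2b). \]
In the standard representation it sends $e$ to $-e/2$, so the multiple is $-1/4$. Therefore
\[ d\xi(X,Y)=-\tfrac12(a+2)(b+1)w. \]

The local system $\ker Z\subset\W$ descends to the elliptic curve below $F$. Both $d\xi$ and a Poincar\'e dual form of $C_P\otimes w$ are pulled back from this curve. There $H^2$ is the space of coinvariants, and both classes are multiples of the class of $w$. So the Poincar\'e dual form has a primitive which is a multiple of $\xi$ plus a pulled back form. The latter integrates to zero over the fibres. Comparing with the case $a=b=0$, we see that the linking number with any other fibre is $2(w,w')/((a+2)(b+1))$ times the ordinary linking number of two fibres. (For a fibre close to $C_P$ we use that $(hw,w')=(w,w')$ for $h$ in the Heisenberg group and $w,w'\in W_P$, which follows by considering weights for $uu'$.)

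The ordinary linking number is $1/2N$, because the circle bundle has degree $-2N$. Finally, $\eta(\tau')^{-2}$ has order $-N/12$ at the cusp. So $C'_P$ differs from a nearby fibre by $-N/12$ meridians of $C_P$.
\end{proof}

Let $S_k(N)$ be the space of cusp forms of weight $k$ on $Y(N)$. By \eqref{H1D}, the inner part of $H^1(\D[N],\W)_\C$ is the sum of $I(S_k(N))$ and its complex conjugate.

\begin{prop}\label{gram}
The kernel of $\gamma_1$ on $I(S_k(N))$ is the kernel of $\Delta-t$, and $\Delta\leq t$ on this space. If $a=b$, then $\ker\gamma_0\subset\ker(\Delta-t)$. In particular $\gamma_0$ is injective unless $a=b\leq2$.
\end{prop}

\begin{proof} Let $\alpha,\beta$ be inner classes in \eqref{H1D}. We represent each $\alpha_P$ by a one-cycle with coefficients on the graph $G\subset Y(N)$ dual to the Farey triangulation. We represent each $\beta_P$ by a compact one-cycle transverse to $G$. Then $\gamma_1\alpha$ is the class of the locally finite cycle $\sum_P\alpha_P\times Y_{P^\perp}$. This meets $B_u$ in the two-cycle $\sum_{P\subset u^\perp}\alpha_P\times C_P$, lying over $G$.

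The second homology of $B_u|_G$ is an extension of $H_1(G,H_1(F,\W))$ by $H_0(G,H_2(F,\W))=0$. By Lemma \ref{link}, our two-cycle therefore bounds in $B_u|_G$. Cut off the ends of the locally finite cycle and attach the bounding chains. We obtain a compact cycle representing $\gamma_1\alpha$, so this class is inner.

The push-off of $\sum_P\beta_P\times Y_{P^\perp}$ meets this compact cycle only in the attached chains, and only over points where some $\beta_{P'}$ crosses an edge of $G$. In the fibre over such a point, the attached chain bounds a combination of the circles $C_P$. So the intersection number there is a sum of linking numbers. Up to a universal sign,
\begin{align*}
\gamma_1\alpha\cdot\gamma_1\beta&=\sum_{\pm u}\ \sum_{P,P'\subset u^\perp}\Big(\frac1{12tN}-\delta_{P,P'}\frac N{12}\Big)\,\alpha_P\cdot\beta_{P'}\\
&=\frac{\nu N}{12t}\sum_P\alpha_P\cdot\big((\Delta-t)\beta\big)_P,
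\end{align*}
where $\nu$ is the number of cusps of $Y(N)$.

The cup product polarizes $H^3_!(\A_2[N],\W)$. Indeed, on a projective compactification we have $I\!H^1\subset H^1(\A_2[N],\W)=0$. So $I\!H^3$ is primitive, and is polarized by the cup product \cite{Saito}. The image of $H^3_c$ in it is a Hodge substructure, hence nondegenerate, and maps isomorphically onto $H^3_!$.

If $\alpha\in I(S_k(N))$, then $\gamma_1\alpha$ has Hodge type $(a+2,b+1)$. Taking $\beta=\bar\alpha$, we find that the Petersson product $\la(t-\Delta)\alpha,\alpha\ra$ is a fixed nonzero multiple of the squared Hodge norm of $\gamma_1\alpha$. The multiple is positive, since $\Delta$ has a kernel. This proves the first assertion.

Now let $a=b$ and $\beta\in H^0(\D[N],\W)$. Cap off the cycle $\{\mathrm{pt}\}\times Y_{P^\perp}$ in the same way, and intersect it with the push-off of $\D[N]$ with coefficients $\beta$. The same sum appears, and gives a nonzero multiple of $((\Delta-t)\beta)_P$. This must vanish if $\gamma_0\beta=0$. For the last assertion, note that $t>1$ when $a=b\geq3$.
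\end{proof}

\section{The spectrum of the averaging operator}

The operator $\Delta$ is compatible with changing $N$. So $I(\sigma)$ and $\Delta$ are defined for smooth representations $\sigma$ of $\SL_2(\widehat\Z)$ or $\SL_2(\Z_p)$, and are compatible with tensor products over the primes. Let $\lambda(\sigma)$ be the supremum of the eigenvalues of $\Delta$ on $I(\sigma)$.

A uniformly distributed vector in $\widehat\Z^2$ is a random scalar times a uniformly distributed primitive vector. Hence in a tensor product of an arbitrary and a primitive vector, we may exchange which of the two is primitive without changing the distribution. We call this the \emph{exchange rule}.

\begin{notation} For $m\mid n$, let $\Gamma(m,n)\subset\SL_2(\Z)$ be the subgroup fixing the first basis vector modulo $n$ and the second modulo $m$. Let $\mu(m,n)$ be the mean value, over primitive $(x,y)\in\widehat\Z^2$, of the reciprocal of the order of $(x,y)$ in $\Z/n\times\Z/m$.\end{notation}

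These orders are the widths of the cusps of $\Gamma(m,n)$, where the width means the least power of the corresponding transvection that lies in the group. The function $\mu$ is multiplicative, and
\begin{equation}\label{mu}
\mu(p^i,p^j)=p^{-j}\Big(1+(j-i)\frac{p-1}{p+1}\Big).
\end{equation}

\begin{lem}\label{lower} If a representation $\sigma$ of $\SL_2(\Z/n)$ has a nonzero vector fixed by $\Gamma(m,n)$, then $\Delta$ has an eigenvalue at least $\mu(m,n)$ on $I(\sigma)$, already in level $n$.\end{lem}

\begin{proof} The fixed vector attaches an element $v(x,y)\in\sigma(Q)$ to every primitive $x\in Q$ and $y\in Q/m$ with $\la x,y\ra=1$. Fix a symplectic pair $(e,e')$ in $\Lambda/n$. Call $u$ admissible if $\la u,e\ra=0$, if $\la u,e'\ra\equiv0\pmod m$, and if $e$ is primitive in $u^\perp/u$. Put $\phi_u=v(e,e')$ for admissible $u$, and $\phi_u=0$ otherwise.

Let $u$ be admissible. As $P$ runs over the planes in $u^\perp$, the components of $e$ and of $e'\bmod m$ in $P^\perp$ are $xu$ and $yu$, with $(x,y)$ uniformly distributed in $\Z/n\times\Z/m$. A primitive $u'\in P^\perp$ is admissible if and only if $\la u',u\ra(x,y)=0$. In that case $\phi_{u'}$ and $\phi_u$ agree in $\sigma(P)$. By the exchange rule this has probability $\mu(m,n)$. Hence $\la R^\ast R\phi,\phi\ra=\mu(m,n)\|\phi\|^2$.
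\end{proof}

\begin{defn} Let $\pi$ be an irreducible infinite-dimensional unitary representation of $\GL_2(\Q_p)$, of conductor $p^c$. It is \emph{minimal} if no twist of it has smaller conductor. Its \emph{type} is then $(p^{\lfloor c/2\rfloor},p^{\lceil c/2\rceil})$ if $\pi$ is supercuspidal, and $(1,p^c)$ otherwise.\end{defn}

We use the standard theory of these representations \cite{JL}, and the fact that the central character of a supercuspidal one has conductor at most $p^{c/2}$ \cite[Proposition 3.4]{Tunnell}. Suppose that a nonzero vector is fixed by $(\begin{smallmatrix}1&p^i\\0&1\end{smallmatrix})$ and $(\begin{smallmatrix}1&0\\p^j&1\end{smallmatrix})$. We may take it to be an eigenvector for the diagonal units, and then some twist of $\pi$ has conductor at most $p^{i+j}$. For minimal $\pi$, such a vector therefore forces
\begin{equation}\label{minimal} i+j\geq c. \end{equation}

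\begin{prop}\label{upper} Let $\pi$ be minimal of type $(m,n)$. If $\pi$ is not special, then $\lambda(\pi)\leq\mu(m,n)$. If $\pi$ is special, then $\lambda(\pi)\leq2/p$.\end{prop}

\begin{proof} \emph{Principal series.} We may assume $c>0$. As a representation of $\SL_2(\Z_p)$, $\pi$ consists of the functions on primitive vectors which are homogeneous for a character $\chi$ of conductor $p^c$. An element of the source of $R$ is thus a function $\phi(u,e)$ on bases of Lagrangian summands. It is invariant under scaling $u$ and under $e\mapsto e+xu$, and $\chi$-homogeneous in $e$. Let $\Pi_j$ be the average over the substitutions $u\mapsto u+se$ with $s\in p^j\Z_p$, and put $\Pi_{-1}=0$.

Fix $e$. The planes containing $e$ form an affine plane, and those orthogonal to $u$ form an affine line in it. The vectors $u+se$ give the parallel lines. Thus $R$ is the adjoint of the Radon transform. A character of order $p^j$ is constant along a proportion $1/\psi_j$ of all directions, where $\psi_j=\#\mathbf P^1(\Z/p^j)$, and averages to zero along the others. Hence
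\[ \|R\phi\|^2\leq\sum_{j\geq0}\psi_j^{-1}\|(\Pi_j-\Pi_{j-1})\phi\|^2. \]
If $s\notin p^c\Z_p$, choose a unit $\epsilon\equiv1\pmod s$ with $\chi(\epsilon)\neq1$. The substitution $e\mapsto\epsilon e+s^{-1}(\epsilon-1)u$ multiplies $\phi(u,e)$ by $\chi(\epsilon)$ and leaves $\phi(u+se,e)$ unchanged. So these two functions are orthogonal. It follows that $\|\Pi_j\phi\|^2\leq p^{j-c}\|\phi\|^2$ for $j\leq c$. Since $\psi_j$ is increasing, partial summation gives
\[ \lambda(\pi)\leq p^{-c}+\sum_{j=1}^c\frac{p^{j-c}-p^{j-1-c}}{\psi_j}=\mu(1,p^c). \]

\emph{Discrete series.} Apply the exchange rule to $u\otimes(x,y)$ in \eqref{Delta}, and use the equivariance of $\alpha$ to make $(x,y)=(0,1)$. We get $\la\Delta\alpha,\alpha\ra=\la\Delta_0\alpha,\alpha\ra$, where $\Delta_0\alpha(e,e')$ is the average of $\alpha(e,e'+w)$ over all $w$ orthogonal to $e$ and $e'$.

Fix a symplectic pair $(e,e'_0)$. Write $e'=e'_0+w+se$ with $w$ orthogonal to this pair, and expand
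\[ \alpha(e,e')=\sum_{x\in\Q_p/\Z_p}e^{2\pi ixs}\alpha_x(w). \]
The vectors orthogonal to $e$ and $e'$ are the $w'+\la w,w'\ra e$. So $\Delta_0$ replaces $\alpha_x(w)$ by $\avg_{w'}e^{2\pi ix\la w,w'\ra}\alpha_x(w')$. If $x$ has order $d$, this is a Fourier transform on $(\Z/d)^2$, of norm $1/d$.

In the Kirillov model, $(\begin{smallmatrix}1&s\\0&1\end{smallmatrix})$ acts on functions of $y\in\Q_p^\times$ by $e^{2\pi isy}$. So $\alpha_x(w)$ is supported where $1/d=\min(1,|y|^{-1})$. Hence $\lambda(\pi)$ is at most the supremum, over unit vectors $v$, of
\[ \int_{\SL_2(\Z_p)}\int_{\Q_p^\times}|(\pi(g)v)(y)|^2\,|y|^{-1}\,d^\times y\,dg. \]
By the Iwasawa decomposition, this is the square integral of the Whittaker function of $v$ over $\GL_2(\Q_p)$, modulo the centre and the unipotent subgroup. It converges for discrete series and is invariant under $\GL_2(\Q_p)$. So it has the same value for all unit vectors, and we may choose $v$.

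If $\pi$ is special, take the newvector, whose absolute value is proportional to $|y|\mathbf 1_{\Z_p}(y)$. Its translates by elements outside the Iwahori subgroup have absolute value $|py|\mathbf 1_{\Z_p}(py)$. The integral is $(1+p^{-1})\cdot2/(p+1)=2/p$.

If $\pi$ is supercuspidal, let $U$ be the group of matrices congruent to $1$ modulo $m$ whose lower left entry is divisible by $n$. It fixes a translate $v$ of the newvector. It is normal in the group $J$, defined as $\GL_2(\Z_p)$ if $m=n$ and as the Iwahori subgroup otherwise. The matrices $(\begin{smallmatrix}1&m/p\\0&1\end{smallmatrix})$ and $(\begin{smallmatrix}1&0\\n/p&1\end{smallmatrix})$ lie in $J$, and by \eqref{minimal} neither has a nonzero fixed vector in $\pi^U$. Conjugating by $J$, we see that $\pi(g)v$ is supported on $|y|=m$ if $g\in J$, and on $|y|=n$ otherwise. The integral is therefore $(m^{-1}+pn^{-1})/(p+1)=\mu(m,n)$.
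\end{proof}

\begin{lem}\label{compact} Each nonzero eigenvalue of $\Delta$ on $I(\pi)$ has finite multiplicity. Eigenvectors with eigenvalue $1$ are fixed by $\Sp_4(\Z_p)$.\end{lem}

\begin{proof} The set of symplectic pairs is $\Sp_4(\Z_p)/\SL(P^\perp)$. By \eqref{Delta}, $\Delta$ is right convolution with $\theta=\theta_1\ast\theta_2\ast\theta_1$, where $\theta_1$ and $\theta_2$ are the Haar measures of $\SL(P^\perp)$ and of the Heisenberg group of some $u\in P^\perp$. These two groups generate $\Sp_4(\Z_p)$, which gives the second assertion.

A long enough product of the two groups dominates $\Sp_4$, so the product map is submersive outside a null set. Hence some convolution power of $\theta$ is absolutely continuous. By the Riemann--Lebesgue lemma, only finitely many irreducible representations of $\Sp_4(\Z_p)$ can contribute to a given nonzero eigenvalue. Each has finite multiplicity in $I(\pi)$, because $\pi$ is admissible for $\SL_2(\Q_p)$.
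\end{proof}

\section{Cusp forms}

\begin{lem}\label{valence} Let $k\geq2$. If $\Gamma(m,n)$ has a nonzero cusp form of weight $k$, then $k\geq12\mu(m,n)$. The solutions of $k=12\mu(m,n)$ are those listed in Table \ref{etatable}. For each of them the space of cusp forms is spanned by $g(\tau/m)$.\end{lem}

\begin{proof} By the valence formula, $k/12$ is at least the mean order of vanishing at infinity of the $\SL_2(\Z)$-translates of the form, measured in powers of $e^{2\pi i\tau}$. Each order is at least the reciprocal of the width. This gives the inequality. If equality holds then the space has dimension at most one, as otherwise some form would vanish to higher order at infinity.

By \eqref{mu}, the nontrivial pairs of prime powers with $12\mu\geq2$ are the following.
\[ \begin{array}{c|cccccccc}
(m,n)&(1,2)&(2,2)&(1,4)&(2,4)&(4,4)&(1,8)&(2,8)&(4,8)\\
12\mu&8&6&5&4&3&3&5/2&2\\ \hline
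(m,n)&(1,3)&(3,3)&(1,9)&(3,9)&(1,5)&(5,5)&(1,7)&(1,11)\\
12\mu&6&4&8/3&2&4&12/5&3&2
\end{array} \]
Thirteen of these values are integers. Products over two primes give seven more solutions, products over three primes give none, and $(1,1)$ gives $k=12$. These are the $21$ entries of the table. By \cite{DKM,Koike}, each $g$ is a newform of weight $k$ and level $mn$. Its character is trivial for even $k$, and has conductor $4,7,8,3,4$ respectively for the five entries of odd weight. As the conductor divides $n$, the form $g(\tau/m)$ is modular for $\Gamma(m,n)$.
\end{proof}

\begin{prop}\label{cuspidal} Part {\rm(2)} of Theorem \ref{main} holds. Moreover, the union over all $N$ of the cuspidal parts of $\ker\gamma_1$ is finite-dimensional.\end{prop}

\begin{proof} For a newform $g$ of weight $k$, let $\mathcal S_g$ be the span of its translates under $\GL_2^+(\Q)$. As a representation of $\SL_2$ over the finite ad\`eles, it is a quotient of the finite part $\bigotimes\pi_p$ of the automorphic representation of $g$. It depends only on the class of $g$ up to twist. So $\bigcup_NS_k(N)$ is the sum of the spaces $\mathcal S_g$ for which all $\pi_p$ are minimal. By Proposition \ref{gram}, we must decide when $t$ is an eigenvalue of $\Delta$ on $I(\mathcal S_g)$.

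We first sharpen Proposition \ref{upper} for the Steinberg representation: if $p\leq11$, then
\begin{equation}\label{St} \lambda(\mathrm{St}_p)\leq\mu(1,p)=2/(p+1). \end{equation}
For $p=2,3,5,11$, let $g$ be the eta product attached to $(1,p)$, of weight $24/(p+1)$. Its component at $p$ is an unramified twist of $\mathrm{St}_p$. This is irreducible for $\SL_2(\Q_p)$, so it embeds in $\mathcal S_g$. Now \eqref{St} is the inequality $\Delta\leq t$ of Proposition \ref{gram}, taken with $b=0$. In the same way, the form of level $14$ gives $\lambda(\mathrm{St}_2)\lambda(\mathrm{St}_7)\leq1/6$. Since $\lambda(\mathrm{St}_2)\geq2/3$ by Lemma \ref{lower}, this settles $p=7$.

Now let $g$ be any newform with all $\pi_p$ minimal, and let $(m,n)$ be the product of their types. Then $g$ has level $mn$ and its character has conductor dividing $n$. So $g(\tau/m)$ is a cusp form for $\Gamma(m,n)$. Suppose that $t$ is an eigenvalue on $I(\mathcal S_g)$. As $t\geq1/6>2/13$, no $\pi_p$ with $p\geq13$ is special. Proposition \ref{upper}, \eqref{St} and Lemma \ref{valence} give
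\[ t\leq\prod_p\lambda(\pi_p)\leq\mu(m,n)\leq\frac{a-b+2}{12}\leq\frac{(a+2)(b+1)}{12}=t. \]
So equality holds throughout. Thus $b=0$, and $g$ is the eta product attached to $(m,n)$.

The space $\mathcal S_g$ contains no nonzero form on $Y(N)$ unless $n\mid N$. For discrete series components this follows from \eqref{minimal}, and for principal series from the homogeneity under $\chi$. Conversely, let $g$ be in the table and $b=0$. Then Lemma \ref{lower} and the inequality $\Delta\leq t$ show that $t$ is an eigenvalue on $I(\mathcal S_g)$ in level $n$. The translates of $H_g$ span an isotypic rational Hodge structure, so part (2) follows.

Finally, since $t=\prod\lambda(\pi_p)$, the eigenspace for $t$ in $\bigotimes I(\pi_p)$ is the tensor product of the top eigenspaces. By Lemma \ref{compact} these are finite-dimensional, and one-dimensional at the unramified primes.
\end{proof}

\section{Eisenstein classes}

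As in \cite{P3,Watanabe}, we detect Eisenstein classes at the zero-dimensional cusps. The nonvanishing of an $L$-value used there is replaced by a study of piecewise polynomial functions on the Farey triangulation. Bernoulli numbers will enter as they do in the work of Kohnen and Zagier on rational periods \cite{KZ}.

Let $\alpha\in H^1(\D[N],\W)$. For a symplectic basis $u,u'$ of $P$, the cohomology of $W_P$ on a circle around the cusp $u$ of $Y_P$ is spanned by $(u^2)^\ast\otimes u'^{\,k-2}$. Let $r(P,u)$ be the coefficient of the restriction of $\alpha_P$. Then $\alpha$ is inner if and only if $r=0$.

\begin{defn} A \emph{Lagrangian pair} is a basis $(u,v)$ of a Lagrangian summand of $\Lambda$ or $\Lambda/N$. For such a pair, let $f(u,v)$ be the sum of $r(P,u)$ over the $N$ planes $P\subset\Lambda/N$ with $u\in P$ and $v\in P^\perp$.\end{defn}

Note that $f(u,v)$ is unchanged when $v$ is multiplied by a unit of $\Z/N$.

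\begin{lem}\label{radon} The function $f$ determines $r$. If $f$ is invariant under $v\mapsto v+Mu$, then $f(u,v)$ depends on $v$ only modulo $M$.\end{lem}

\begin{proof} The numbers $f(u,v+su)$ are the sums of $r(-,u)$ over a family of parallel lines in the affine plane of all $P\ni u$. Their Fourier transform in $s$ gives the Fourier coefficients of $r(-,u)$ at the characters which are constant on these lines. Every character arises for some $v$. Under the hypothesis, only characters of order dividing $M$ occur in $r(-,u)$, so a sum over a line depends only on the line modulo $M$.\end{proof}

Put $w=a+b+2$.

\begin{prop}\label{spline} Suppose that $\gamma_1\alpha=0$. Then there are functions $q_j$ on the Lagrangian pairs in $\Lambda/N$ such that the elements
\[ q(u,v)=\sum_{j=0}^w q_j(u,v)\,u^jv^{w-j}\in\Sym^w\Lambda_\C, \]
defined for Lagrangian pairs in $\Lambda$, satisfy
\begin{gather}
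q(u,v)=q(-u,-v)=q(v,-u-v),\label{triangle}\\
q(u,v)-q(v,-u)=f(u,v)\,u^bv^{a+2}-(-1)^af(v,-u)\,u^{a+2}v^b.\label{jump}
\end{gather}
\end{prop}

\begin{proof} Let $L\subset\Lambda$ be an oriented Lagrangian summand. The quotient of the Siegel upper half space by the level $N$ stabilizer of $L$ is a bundle of three-tori over $Y(N)\times\R_{>0}$. The tori have Lie algebra $\mathfrak u=\Sym^2L_\R$. Restrict this bundle to the graph $G$, with the determinant of the imaginary part large and fixed. By reduction theory, the preimage of $\D[N]$ then consists of two-tori lying over the points where $G$ crosses a Farey edge $\{u,v\}$. There is one for each $P\subset \Lambda/N$ with $u\in P$ and $v\in P^\perp$, and its Lie algebra is $\mathfrak t=\la u^2,v^2\ra$.

The restriction of $\gamma_1\alpha$ lies in the subspace $H^1(G,H^2(\mathfrak u,W))$ of the cohomology of the bundle. It is represented by the cochain obtained from the Gysin maps $H^1(\mathfrak t,W)\to H^2(\mathfrak u,W)$ of these tori. By Kostant's theorem, $H^2(\mathfrak u,W)\cong\Sym^wL$ as a representation of $\SL(L)$.

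The class $(u^2)^\ast\otimes u'^{\,k-2}$ has weight $(-k,0)$ for the torus scaling $u$ and $v$. So its image is a multiple of $u^bv^{a+2}$. The kernel of the Gysin map is the image of the operator $uv$ on $H^1(\mathfrak t,W)$. All weights of $H^1(\mathfrak t,W)$ have the form $(-2-i,j)$ or $(i,-2-j)$ with $i,j\geq0$, and $(-k-1,-1)$ is not among them. So the multiple is nonzero, and we normalize it to be one.

For a positive basis $(u,v)$, the cochain thus takes the value on the right hand side of \eqref{jump} on the edge of $G$ pointing into the triangle $\{u,v,u+v\}$. The two terms come from $\alpha_P$ and $\alpha_{P^\perp}$. By assumption the cochain is the coboundary of a function on triangles. Let $q(u,v)$ be its value on $\{u,v,u+v\}$. Choosing these functions equivariantly for the level $N$ subgroup of $\Sp(\Lambda)$ makes the $q_j$ periodic.
\end{proof}

Let $(Sf)(u,v)=f(v,-u)$ and $f'=(-1)^aSf$. For $x\in\Q/\Z$, a subscript $x$ denotes the component of a periodic function on which $v\mapsto v+u$ acts by $e^{2\pi ix}$. Write $\Pi_0f$ for the component with $x=0$. Put
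\[ h(u,v)=\tfrac12\big(q(u,v)+q(v,-u)\big)=\sum_jh^{(j)}(u,v)\,u^jv^{w-j}. \]
Then $h(v,-u)=h(u,v)$, that is,
\begin{equation}\label{sym} h^{(j)}=(-1)^jSh^{(w-j)}. \end{equation}

By \eqref{triangle} we have $q(v,-u)=q(u,v-u)$. On polynomials whose coefficients have frequency $x$, the substitution $v\mapsto v+u$ is $\exp(2\pi ix+\partial)$, where $\partial=u\,\partial/\partial v$. So if $J$ denotes the right hand side of \eqref{jump}, then
\begin{equation}\label{coth}
h_x=\tfrac12\coth\Big(\frac{2\pi ix+\partial}2\Big)J_x\quad(x\neq0),\qquad \partial h_0=\frac\partial2\coth\Big(\frac\partial2\Big)J_0.
\end{equation}
For $j\geq1$, let $C_j$ be the operator which multiplies the component of frequency $x$ by
\[ c_j(x)=(-1)^jj!\sum_{0\neq y\in x+\Z}(2\pi iy)^{-j-1}. \]
Note that $c_j(0)=B_{j+1}/(j+1)$. Expanding \eqref{coth} in powers of $\partial$ gives
\begin{equation}\label{coeff}
h^{(b+j)}=\binom{a+2}jC_jf-\delta_{j,k-1}\frac{\Pi_0f'}{b+1}\qquad(1\leq j\leq k-1).
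\end{equation}
Since $v^w$ is not in the image of $\partial$, we also get
\begin{equation}\label{bzero} \Pi_0f=0\quad\text{if }b=0. \end{equation}
For $a>b$, equations \eqref{sym} and \eqref{coeff} applied to $h^{(a+1)}$ and $h^{(b+1)}$ yield
\begin{equation}\label{key}
\binom{a+1}bC_{k-1}f=(-1)^{a+1}S\Big((b+1)C_1f-\frac{S^{-1}\Pi_0Sf}{a+2}\Big).
\end{equation}

\begin{prop}\label{eis1} If $a+b>10$, then every element of $\ker\gamma_1$ is inner.\end{prop}

\begin{proof} By Lemma \ref{radon} it suffices to show that $f=0$.

\emph{Suppose that $k\geq5$ is odd.} By \eqref{sym} and \eqref{coeff},
\[ \binom{a+2}{k-2}\|C_{k-2}f\|=\binom{a+2}2\|C_2f\|. \]
We have $c_2(0)=0\neq c_{k-2}(0)$. For $0<|x|\leq\frac12$ we have $|c_2(x)|\leq2|2\pi x|^{-3}$ and $|c_{k-2}(x)|\geq(k-2)!\,|2\pi x|^{1-k}$. So at every frequency, the multiplier on the left is at least $\prod_{i=b+3}^a(i/\pi)>1$ times the one on the right. Hence $f=0$.

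\emph{Suppose that $k\geq4$ is even, and $(a,b)\neq(7,5)$.} Put $A=(b+1)C_1$ and $B=\binom{a+1}bC_{k-1}$. The multiplier of $A$ is $A_0=(b+1)/12$ at $x=0$. Elsewhere it is $(b+1)/(4\sin^2\pi x)\geq3A_0$. The ratio $|B|/A$ of the multipliers at $x=0$ is
\[ \rho=\frac{12|B_k|}{k(b+1)}\binom{b+k-1}b. \]
At $x\neq0$ the ratio is at least $3\rho$. Indeed, $\sum y^{-k}/\sum y^{-2}$ is at most $1$ for $x=0$, while for $x\neq0$ Jensen's inequality bounds it below by
\[ \Big(\sum y^{-4}\Big/\sum y^{-2}\Big)^{(k-2)/2}=\Big(\frac{\pi^2}{\sin^2\pi x}-\frac{2\pi^2}3\Big)^{(k-2)/2}>3. \]
Write $f=f_0+\tilde f$. As $S^{-1}\Pi_0S$ is an orthogonal projection and $1/(a+2)\leq2A_0$, equation \eqref{key} gives
\[ \rho\,\big(A_0^2\|f_0\|^2+9\|A\tilde f\|^2\big)^{1/2}\leq\|Bf\|\leq A_0\|f\|+\|(A-A_0)\tilde f\|\leq A_0\|f_0\|+\tfrac43\|A\tilde f\|. \]
If $b=0$, then $k\geq14$, so $\rho\geq1$. Also $f_0=0$ by \eqref{bzero}, and so $f=0$. In general, the Cauchy--Schwarz inequality shows that $f=0$ as soon as $\rho>\sqrt{97}/9$. For fixed $k$, the number $\rho$ increases with $b$. Its values at $(k,b)=(4,6),(6,4),(8,3),(10,2)$ are $\frac65,\frac65,\frac32,\frac53$. For $k\geq12$ and $b=1$ it is $6|B_k|>\frac32$. This covers all cases.

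\emph{Suppose that $k\leq3$ or $(a,b)=(7,5)$.} Then $b\geq5$. Since $J$ is divisible by $u^b$, equation \eqref{coth} shows that $q=h+J/2$ is divisible by $u^{b-1}$. By \eqref{triangle},
\[ q(u,v)=(uv(v+u))^{b-1}Q,\qquad q(v,-u)=(uv(v-u))^{b-1}Q', \]
with $Q,Q'$ of degree $k+3-b$. This degree is negative unless $(a,b)$ is $(7,6)$, $(6,5)$ or $(7,5)$. By \eqref{jump}, the polynomial $(v+u)^{b-1}Q-(v-u)^{b-1}Q'$ is a combination of $uv^{k+1}$ and $u^{k+1}v$. In the first two cases, comparing the remaining coefficients gives $Q=Q'=0$.

In the third case it gives $Q=xv^2-\frac23(x+y)uv+yu^2$ for some $x,y$. Consider the values of $Q$ at the primitive linear forms annihilating $u$, $v$ and $u+v$. They are $x$, $y$ and $\frac53(x+y)$. By \eqref{triangle}, each of the three is $\frac53$ times the sum of the other two, so they all vanish. In every case $q=0$, and hence $f=0$.
\end{proof}

\begin{prop}\label{eis2} For fixed $(a,b)$ there is a principal congruence subgroup of $\Sp(\Lambda)$ which fixes the function $r$ of every $\alpha\in\ker\gamma_1$, in every level.\end{prop}

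\begin{proof} All implied constants depend only on $a$ and $b$. Let $\mathcal F$ be the space of functions $f$ on Lagrangian pairs modulo $N$ which are invariant under scaling $v$, and for which \eqref{triangle} and \eqref{jump} have a solution. Let $0\neq f\in\mathcal F$.

We claim that $\|h\|\ll\|f\|$. The solution $q$ is a vector in the tensor product of $\Sym^w\C^2$ with a unitary representation of $\SL_2(\Z)$. By \eqref{triangle} and \eqref{jump}, a set of generators moves it by $O(\|f\|)$, and hence so does any fixed element. A hyperbolic element has at most one eigenline in $\Sym^w\C^2$ with eigenvalue of modulus one. The components of $q$ along its other eigenlines are therefore $O(\|f\|)$. Two hyperbolic elements with different axes give the claim.

For $x\neq0$, the coefficient of $u^{a+2}v^b$ in \eqref{coth} is
\[ h^{(a+2)}_x=\binom{a+2}kc_k(x)f_x-\frac{\cot\pi x}{2i}f'_x. \]
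So for small $x>0$ we have
\[ \big|\,\kappa(x)\|f_x\|-\|f'_x\|\,\big|\ll x\|h_x\|, \]
where $\kappa(x)$ is asymptotic to a positive multiple of $x^{-k}$. Now $f$ is invariant under scaling $v$, and $f'$ under scaling $u$. Hence $\|f_x\|$ and $\|f'_x\|$ depend only on the order $d$ of $x$. Let $\ell\ll\log d$ be the least prime not dividing $d$, and apply the estimate at $1/d$ and at $\ell/d$. For large $d$ we have $\kappa(1/d)\geq2\kappa(\ell/d)\geq2$, and therefore
\[ \|f_x\|+\|f'_x\|\ll\frac{\log d}d\big(\|h_{1/d}\|+\|h_{\ell/d}\|\big). \]
There are at most $d$ frequencies of order $d$. Summing over all $x$ of order greater than $d_0$, we get
\[ \sum\big(\|f_x\|^2+\|f'_x\|^2\big)\ll\frac{(\log d_0)^2}{d_0}\|h\|^2\ll\frac{(\log d_0)^2}{d_0}\|f\|^2. \]

Choose $d_0$ large and put $M=d_0!$. Let $\SL_2(\widehat\Z)$ act on Lagrangian pairs by change of basis. Then every elementary matrix congruent to $1$ modulo $M$ moves $f$ by less than $\|f\|/6$. Every element of the level $M^2$ subgroup $K\subset\SL_2(\widehat\Z)$ is a product of at most six such matrices. So the average of $f$ over $K$ is nonzero. As $K$ is normal in $\GL_2(\widehat\Z)$, averaging over $K$ preserves $\mathcal F$. Applying what we have shown to the difference of $f$ and its average, we conclude that $K$ acts trivially on $\mathcal F$.

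Now let $f$ come from $\alpha\in\ker\gamma_1$. By Lemma \ref{radon}, it also depends on $v$ only modulo $M^2$. View $f$ as a function on $\Sp_4(\widehat\Z)$. It is then right invariant under the level $M^2$ root groups of both simple roots and their negatives. These generate an open subgroup depending only on $M$. So $f$, and hence $r$, has bounded level.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] Part (2) is Proposition \ref{cuspidal}. Since the forms in Table \ref{etatable} have weight at most $12$, part (1) follows from (2) and Propositions \ref{gram} and \ref{eis1}. There remain finitely many pairs $(a,b)$. By Propositions \ref{cuspidal} and \ref{eis2}, the principal congruence subgroup of some level $N_0$ acts trivially on both graded pieces of $\ker\gamma_1$, for all of these pairs and all $N$. It acts through a finite group, so it acts trivially on $\ker\gamma_1$. This is (3).\end{proof}

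\section{The case $N=1$}

\begin{notation} Let $s_j$ be the dimension of the space of cusp forms of weight $j$ for $\SL_2(\Z)$, and $\cusp_j=H^1_!(\A_1,\V_{j-2})$. Put $\tate=\Q(-1)$ and $\E_j=H^1_c(\A_1,\V_j)$. Thus $\E_j=\cusp_{j+2}+1$ for even $j>0$, and $\E_j=0$ otherwise. As in \cite{P2}, $\overline\cusp_{a-b,b+3}$ denotes the pure Hodge structure of weight $a+b+3$ attached to the Siegel cusp forms of type $\Sym^{a-b}\otimes\det^{b+3}$. A bracket $[\ ]$ is $1$ if the condition in it holds, and $0$ otherwise.\end{notation}

There is no cohomology when $a+b$ is odd, and $\M_2$ has the rational cohomology of a point. So let $a+b>0$ be even. By \cite[Theorem 2.1]{P2}, the groups $H^i_c(\A_2,\W)$ vanish unless $2\leq i\leq4$, and $H^4_c(\A_2,\W)=[a=b\text{ even}]\,s_{a+b+4}\tate^{b+2}$. In the Grothendieck group,
\begin{align*}
H^3_c(\A_2,\W)-H^2_c(\A_2,\W)={}&\overline\cusp_{a-b,b+3}+\cusp_{a+3}-\cusp_{b+2}-s_{a-b+2}+s_{a+b+4}\E_{a-b}\tate^{b+1}\\
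&+[a=b\text{ odd}](s_{2a+4}\tate^{a+1}+1)\\
&+[b=0]\tate-[a>b>0,\ b\text{ even}].
\end{align*}
Call this expression $\mathbf A_{a,b}$. The same theorem shows that $\tate^{b+1}$ does not occur in $H^3_c(\A_2,\W)$ if $b>0$ and $s_{a+b+4}=0$.

By \cite[Proposition 3.4]{P1}, the symmetric summands of \eqref{branch} carry the sign $(-1)^b$ under exchange of the factors. So $H^2_c(\D,\W)$ equals
\[ \mathbf D_{a,b}=\sum_{i=0}^b\tate^{b-i}\Big(\mathrm T\,\E_{(a-b)/2+i}+\sum_{0\leq j<(a-b)/2}\E_{a-b+i-j}\E_{i+j}\Big), \]
where $\mathrm T$ is $\wedge^2$ for even $b$ and $\Sym^2$ for odd $b$.

\begin{thm}\label{levelone} Let $a+b>0$ be even. The map $\gamma_1$ is injective if $s_{a+b+4}>0$. The groups $H^i_c(\M_2,\W_{a,b})$ vanish unless $3\leq i\leq5$. We have $H^5_c=[a=b=2]\,\tate^4$, and
\[ H^4_c=\begin{cases}
(s_{2a+4}-1)\tate^{a+2}&a=b\geq4\text{ even},\\
\tate^{b+1}&a>b>0\text{ and }a+b\in\{4,6,10\},\\
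\cusp_{12}\tate&(a,b)=(10,0),\\
0&\text{otherwise.}\end{cases} \]
Up to semisimplification,
\[ H^3_c=\mathbf A_{a,b}+\mathbf D_{a,b}-\E_{a-b}\tate^{b+1}+[a>b]\,H^4_c. \]
\end{thm}

\begin{proof} The source of $\gamma_0$ is one-dimensional if $a=b$ is even, and zero otherwise. By \cite{P3} or Proposition \ref{gram}, the map is injective unless $a=b=2$, in which case its target vanishes.

By Theorem \ref{main}(2), the cuspidal part of $\ker\gamma_1$ is $\cusp_{12}(-1)$ for $(a,b)=(10,0)$, and zero otherwise. The Eisenstein part of the source of $\gamma_1$ is $\Q(-a-2)$ if $a>b$, and its function $f$ is constant. If it contributes to the kernel, then $a+b\leq10$ by Proposition \ref{eis1}, and $b>0$ by \eqref{bzero}. Moreover, \eqref{key} reads
\[ \binom{a+1}b\frac{B_k}k=(-1)^{a+1}\Big(\frac{b+1}{12}-\frac1{a+2}\Big). \]
This fails for $(5,3)$, $(6,2)$ and $(7,1)$. There the left hand side has absolute value $\frac16,\frac1{12},\frac1{30}$, and the right hand side $\frac4{21},\frac18,\frac1{18}$. In the seven remaining cases $s_{a+b+4}=0$. Then $\Q(-a-2)$ does not occur in the target, so it does occur in the kernel.

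This determines $H^1$ and $H^2$, and hence $H^5_c$ and $H^4_c$ by Poincar\'e duality. Since $H^3_c(\D,\W)=\E_{a-b}\tate^{b+1}$ and $H^2_c(\M_2,\W)=0$, the formula for $H^3_c$ follows from the long exact sequence of the pair $(\A_2,\D)$.
\end{proof}

The Leray spectral sequences of the fibre powers of the universal curve over $\M_2$, and of the spaces $\M_{2,n}^{\mathrm{rt}}$ of curves with rational tails, degenerate. So Theorem \ref{levelone} gives each of their cohomology groups up to semisimplification, for any number of points. Table \ref{small} lists the local systems with $0<a+b\leq8$ that have nonzero cohomology.

\begin{table}[ht]
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c||c|c|c||c||c|c|c|}
\hline
$(a,b)$&$H^3_c$&$H^4_c$&$H^5_c$&$(a,b)$&$H^3_c$&$H^4_c$&$H^5_c$\\ \hline
$(1,1)$&$1$&$0$&$0$&$(6,0)$&$1$&$0$&$0$\\
$(2,2)$&$0$&$0$&$\tate^4$&$(5,3)$&$\tate^2+\tate+1$&$0$&$0$\\
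$(3,1)$&$1$&$\tate^2$&$0$&$(6,2)$&$\tate$&$0$&$0$\\
$(3,3)$&$\tate+1$&$0$&$0$&$(7,1)$&$\tate+2$&$0$&$0$\\
$(4,2)$&$0$&$\tate^3$&$0$&$(8,0)$&$\tate+1$&$0$&$0$\\
$(5,1)$&$\tate+1$&$\tate^2$&$0$&&&&\\ \hline
\end{tabular}
\end{center}
\caption{The groups $H^i_c(\M_2,\W_{a,b})$, up to semisimplification.}
\label{small}
\end{table}

\begin{rem} Watanabe \cite{Watanabe} shows that the relations in the Lie algebra of the relative completion of the genus two mapping class group are bounded by the Eisenstein part of $\ker\gamma_1$. This left eleven possible irreducible summands, of degree at most seven. Theorem \ref{levelone} removes the four with $b=0$, so the relations have degree at most six.\end{rem}

\begin{thebibliography}{99}
\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ ($n\geq3$) and $\Sp_{2n}$ ($n\geq2$)}, Publ. Math. IH\'ES 33 (1967).
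\bibitem{BFG} J. Bergstr\"om, C. Faber and G. van der Geer, \emph{Siegel modular forms of genus 2 and level 2: cohomological computations and conjectures}, Int. Math. Res. Not. (2008).
\bibitem{DKM} D. Dummit, H. Kisilevsky and J. McKay, \emph{Multiplicative products of $\eta$-functions}, Contemp. Math. 45 (1985), 89--98.
\bibitem{FvdG} C. Faber and G. van der Geer, \emph{Sur la cohomologie des syst\`emes locaux sur les espaces de modules des courbes de genre 2 et des surfaces ab\'eliennes I, II}, C. R. Math. Acad. Sci. Paris 338 (2004).
\bibitem{FM1} J. Funke and J. Millson, \emph{Spectacle cycles with coefficients and modular forms of half-integral weight}, arXiv:1108.5309.
\bibitem{FM2} J. Funke and J. Millson, \emph{The geometric theta correspondence for Hilbert modular surfaces}, Duke Math. J. 163 (2014).
\bibitem{Getzler} E. Getzler, \emph{Euler characteristics of local systems on $\M_2$}, Compositio Math. 132 (2002).
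\bibitem{HKW} K. Hulek, C. Kahn and S. Weintraub, \emph{Moduli spaces of abelian surfaces: compactification, degenerations, and theta functions}, de Gruyter, 1993.
\bibitem{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.
\bibitem{KZ} W. Kohnen and D. Zagier, \emph{Modular forms with rational periods}, in Modular forms (Durham, 1983), Horwood, 1984.
\bibitem{Koike} M. Koike, \emph{On McKay's conjecture}, Nagoya Math. J. 95 (1984), 85--89.
\bibitem{Kostant} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961).
\bibitem{Lemma} F. Lemma, \emph{Algebraic cycles and residues of degree 8 $L$-functions of $\mathrm{GSp}(4)\times\GL(2)$}, Int. Math. Res. Not. (2020).
\bibitem{P1} D. Petersen, \emph{Cohomology of local systems on loci of $d$-elliptic abelian surfaces}, Michigan Math. J. 62 (2013).
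\bibitem{P2} D. Petersen, \emph{Cohomology of local systems on the moduli of principally polarized abelian surfaces}, Pacific J. Math. 275 (2015).
\bibitem{P3} D. Petersen, \emph{Tautological rings of spaces of pointed genus two curves of compact type}, Compos. Math. 152 (2016).
\bibitem{Saito} M. Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. 24 (1988).
\bibitem{Sweeting} N. Sweeting, \emph{Tate classes and endoscopy for $\mathrm{GSp}_4$ over totally real fields}, arXiv:2211.10838.
\bibitem{Tunnell} J. Tunnell, \emph{On the local Langlands conjecture for $\GL(2)$}, Invent. Math. 46 (1978).
\bibitem{Watanabe} T. Watanabe, \emph{On the completion of the mapping class group of genus two}, arXiv:1609.05552.
\end{thebibliography}

\end{document}
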